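\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[hmargin=26mm,vmargin={30mm,35mm}]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dof}{\mathbf{dof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}
\title{A Narrow-Stencil Polytopal Method for degenerate Bellman equations}
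\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a method of arbitrary degree $k$ on polytopal meshes for Hamilton--Jacobi--Bellman equations of order $m\in\{1,2\}$, allowing any degeneracy and anisotropy of the diffusion.
The discrete problem is a convex program that couples each element only to its neighbours.
Monotonicity is replaced by a power-law stabilization whose exponents follow the scaling of the chain rule, and we prove that this enforces an approximate comparison principle.
For viscosity solutions in $C^{0,\beta}$ we deduce a maximum-norm error of order $h^{\beta(1-m/(k+1))}|\log h|$.
A fixed stencil therefore reaches every order below the optimal value $\beta$.
For Lipschitz solutions, the previously known orders are $1/2$ for first-order equations and $1/5$ for general degenerate diffusions.
\end{abstract}

\section{Introduction}\label{sec:intro}
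Hamilton--Jacobi--Bellman equations characterize the value functions of deterministic and stochastic control problems \cite{FS}.
They are used in portfolio selection, path planning and front propagation, and they include the Monge--Amp\`ere equation \cite{FJ}.
In many models the noise acts only in some directions, which depend on the state and on the control.
The equation then degenerates, and its viscosity solution is in general no better than Lipschitz or H\"older continuous.

Error estimates for such solutions have relied on monotone schemes \cite{BS}; see \cite{NSZ} for a survey.
For first-order equations, Crandall and Lions \cite{CL} proved the maximum-norm rate $h^{1/2}$, which is sharp already for the upwind scheme applied to linear transport.
For degenerate second-order equations with variable coefficients, the first rates are due to Krylov \cite{K00}, who introduced the method of shaking the coefficients.
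With Lipschitz data, Barles and Jakobsen \cite{BJ05,BJ07} obtained $h^{1/5}$ for monotone finite differences, and Krylov \cite{K05} obtained $h^{1/2}$ when the diffusion splits along fixed lattice directions.
Monotonicity also restricts the stencil: by a theorem of Motzkin and Wasow \cite{MW}, no fixed stencil supports consistent monotone linear discretizations of all elliptic operators.
General diffusions are therefore treated with stencils that widen under refinement, as in semi-Lagrangian schemes \cite{CF,DJ}, whose rate for Lipschitz solutions is again $h^{1/5}$.

Several methods avoid wide stencils in special situations.
Monotone finite elements converge for isotropic diffusions \cite{JS}, and discontinuous Galerkin methods have optimal order for uniformly elliptic equations with Cordes coefficients \cite{SS}.
Feng and Lewis \cite{FL} proved convergence, without a rate, of a non-monotone narrow-stencil scheme on Cartesian grids, stabilized by higher differences.
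Filtered schemes \cite{FO} raise the formal order but still contain a monotone scheme.
As far as we know, two questions have remained open.
Can general degenerate Bellman equations be approximated with a maximum-norm rate on a fixed stencil?
Can the order $1/2$ be exceeded when the coefficients and the solution are merely Lipschitz, even for first-order equations?
This paper answers both in the affirmative.

Our main tool comes from the mixed Virtual Element Method of Haile and Vacca \cite{HV} for the $p$-Laplace equation, which builds on \cite{ABBVV}.
They stabilize with a power of the Euclidean norm of local degrees of freedom.
The exponent is matched to the non-linearity, so that consistency errors can be absorbed by Young's inequality.
We use a sum of such terms, one for each order of differentiation, and match the exponents to the chain rule.
The term so obtained absorbs the error made when a convex function is composed with a discrete function, and this gives a comparison principle for a scheme that is not monotone.
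For an equation of order $m$, polynomials of degree $k\ge m$ and a solution $u\in C^{0,\beta}$, we prove
\[
 \|u-u_h\|_{L^\infty(\Omega)}\le C\,h^{\beta\left(1-\frac{m}{k+1}\right)}|\log h| .
\]

The other ingredients are classical.
We compute a largest subsolution, as in the convex duality approach to optimal control \cite{FV}.
Finite-dimensional versions of that approach \cite{dFVR,LHPT} control the quantity being maximized, that is, a weighted $L^1$ error or a single value; our comparison principle is what gives the maximum norm.
We sample the coefficients at nearby points following \cite{K00}, regularize by sup-convolution and mollification as in \cite{Ishii}, and glue local polynomials in the manner of Whitney \cite{Wh}.

Section~\ref{sec:setting} states the problem and the assumptions, and Section~\ref{sec:scheme} defines the scheme.
Section~\ref{sec:stability} contains the existence result and the comparison principle.
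The error estimates are proved in Section~\ref{sec:error}.
Section~\ref{sec:examples} applies them to periodic, time-dependent and Monge--Amp\`ere problems.
Two technical proofs are postponed to Appendix~\ref{app}.

\section{Setting and continuous problem}\label{sec:setting}
\subsection{Notation and functional spaces}
Let $\Omega\subset\R^d$, $d\ge1$, be a bounded connected Lipschitz domain, and set $d_\Omega(x)\coloneqq\dist(x,\R^d\setminus\Omega)$.
We write $|\cdot|$ for Euclidean norms and for Lebesgue measure, and $B(x,r)$ for closed balls.
The space of polynomials of degree at most $k$ on $\R^d$ is $\Pol^k$, and $[\cdot]_\beta$ is the seminorm of $C^{0,\beta}$.
We fix a smooth function $\varphi\ge0$ with support in $B(0,1)$ and integral one, and put $\varphi_r\coloneqq r^{-d}\varphi(\cdot/r)$.

\subsection{Notation for inequalities}
The letter $C$ denotes positive constants, and $A\lesssim B$ means $A\le CB$.
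They may depend on $\Omega$, on the degree $k$, on the quantities $\beta,\Lambda,z,\nu,\|u\|_{C^{0,\beta}(\Ob)}$ of Assumption~\ref{ass:data}, and on the parameter $\rho$ of Assumption~\ref{ass:mesh}.
All results are stated for mesh sizes $h\le h_0$, where $h_0\in(0,1)$ has the same dependencies and is reduced finitely many times.

\subsection{The Bellman equation}
Let $\mathcal A$ be a non-empty set of controls.
For $\alpha\in\mathcal A$ we are given on $\Ob$ a matrix field $\sigma^\alpha$ with $d$ rows, a vector field $b^\alpha$, and functions $c^\alpha$ and $f^\alpha$.
With $a^\alpha\coloneqq\sigma^\alpha(\sigma^\alpha)^T$, define
\[
 F(y,r,q,X)\coloneqq\sup_{\alpha\in\mathcal A}\big\{-\tr(a^\alpha(y)X)-b^\alpha(y)\cdot q+c^\alpha(y)r-f^\alpha(y)\big\}.
\]
The operator with coefficients frozen at $y$ is $F_y[w](x)\coloneqq F(y,w(x),\nabla w(x),D^2w(x))$.
Given boundary data $g$, the problem reads: Find $u$ such that
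\begin{equation}\label{eq:pde}
 F(x,u,\nabla u,D^2u)=0\quad\text{in }\Omega,\qquad u=g\quad\text{on }\partial\Omega .
\end{equation}
We set $m\coloneqq2$ in general.
If all the $\sigma^\alpha$ vanish, we may take $m\coloneqq1$.

The equation is understood in the viscosity sense \cite{CIL}.
That is, $F(y,u(y),q,Y)\le0$ whenever $y\in\Omega$, $Y$ is symmetric and
\begin{equation}\label{eq:jet}
 u(y+\zeta)\le u(y)+q\cdot\zeta+\tfrac12Y\zeta\cdot\zeta+o(|\zeta|^2),
\end{equation}
and $F(y,u(y),q,Y)\ge0$ whenever the reverse of \eqref{eq:jet} holds.

\begin{assumption}\label{ass:data}
There are $\beta\in(0,1]$ and $\Lambda,\nu>0$ with the following properties.
\begin{enumerate}
\item For all $\alpha$ we have $c^\alpha\ge0$. The norms of $\sigma^\alpha,b^\alpha$ in $C^{0,1}(\Ob)$ and of $c^\alpha,f^\alpha$ in $C^{0,\beta}(\Ob)$ are at most $\Lambda$.
\item Some $z\in C^\infty(\R^d)$ satisfies $F_x[z](x)\le-\nu$ for all $x\in\Ob$.
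\item Problem~\eqref{eq:pde} has a viscosity solution $u\in C^{0,\beta}(\Ob)$.
\end{enumerate}
\end{assumption}

\begin{remark}
The matrices $a^\alpha$ may have any rank and any orientation.
The second condition is a usual hypothesis for uniqueness.
It holds, for instance, if $\inf_{\alpha,x}c^\alpha>0$, if the equation is uniformly elliptic or parabolic, and for the eikonal equation with a positive right-hand side.
The scheme does not use $z$.
\end{remark}

The function $F$ is convex in $(r,q,X)$ and non-decreasing in $r$.
After subtracting a constant from $z$, we therefore have
\begin{equation}\label{eq:z}
 z(x)\le\min_{\Ob}u-\nu,\qquad F_y[z](x)\le-\nu+C|x-y|^\beta\qquad\text{for all }x,y\in\Ob .
\end{equation}
We extend $u$ to a bounded function on $\R^d$ with the same seminorm $[u]_\beta$.

\subsection{Mesh and geometric assumptions}
A mesh $\Omega_h$ is a finite family of compact sets with union $\Ob$ whose pairwise intersections have measure zero.
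The elements are typically polytopes, but they may be curved or non-convex.

\begin{assumption}\label{ass:mesh}
There is $\rho\in(0,\frac12]$, independent of $h$, such that every $E\in\Omega_h$ has diameter at most $h$ and contains a ball $B(x_E,\rho h)$.
\end{assumption}

The \emph{neighbours} of $E$ form the set $\cN_E\coloneqq\{E'\in\Omega_h:\dist(E,E')\le\rho h\}$.
On a shape-regular triangulation, for small $\rho$, these are the elements touching $E$.
A comparison of volumes gives $\#\cN_E\lesssim1$, and all neighbours lie in $B_E\coloneqq B(x_E,3h)$.

On each element we fix a quadrature rule $Q_E$ with positive weights and node set $X_E\subset E$ that is exact on $\Pol^{3k+1}$.
By Tchakaloff's theorem \cite{Tch}, such a rule exists with at most $\dim\Pol^{3k+1}$ nodes.

\section{A stabilized polytopal scheme}\label{sec:scheme}
We fix a degree $k\ge m$ and define
\begin{equation}\label{eq:scales}
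 \theta\coloneqq h^{\frac m{k+1}},\qquad \eps\coloneqq\frac h\theta,\qquad \eta\coloneqq\eps^\beta,\qquad p\coloneqq3(k+1).
\end{equation}
Here $\eps$ is the length on which the discrete solution is expected to be smooth, and $\eta$ is the target accuracy.
The numbers $\theta,\eps,\eta$ tend to zero with $h$.
We assume $\theta\le\frac14$, and we shall often use that $\theta^{k+1}=h^m$ and $h\le\eps\le\eta\le1$.

\subsection{Discrete space}
The discrete space consists of one polynomial per element:
\[
 V_h^k\coloneqq\{v=(v_E)_{E\in\Omega_h}: v_E\in\Pol^k\}.
\]
We identify $v$ with the function equal to $v_E$ on $E$, but regard each $v_E$ as defined on all of $\R^d$.
Polynomials attached to $E$ are expanded in the scaled monomials $((x-x_E)/h)^\gamma$, $|\gamma|\le k$.
We group the local degrees of freedom by order:
\begin{itemize}
\item for $1\le j\le k$, the vector $\dof_E^j(v)$ lists the coefficients of $v_E$ with $|\gamma|=j$;
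\item the vector $\dof_E^{k+1}(v)$ lists all the coefficients of the jumps $v_{E'}-v_E$, $E'\in\cN_E$.
\end{itemize}

\subsection{The interpolation operator}
For a smooth function $w$, let $T_Ew\in\Pol^k$ be its Taylor polynomial at $x_E$, and set $I_hw\coloneqq(T_Ew)_E$.
Taylor's theorem gives
\begin{equation}\label{eq:taylor}
 h^i\|D^i(w-T_{E'}w)\|_{L^\infty(B_E)}\lesssim h^{k+1}\|D^{k+1}w\|_{L^\infty(B_E)}\qquad(0\le i\le k,\ E'\in\cN_E).
\end{equation}

\subsection{Discrete operators and problem}
The stabilization is
\begin{equation}\label{eq:stab}
 s_E(v)\coloneqq\eta\,N_E(v)^p,\qquad\text{where}\quad
 N_E(v)^p\coloneqq\sum_{j=1}^{k+1}\left|\frac{\dof_E^j(v)}{\eta\,\theta^j}\right|^{p/j}.
\end{equation}
All the exponents $p/j$ are at least $3$, so $s_E$ is convex and continuously differentiable.
Its derivative $s_E'(v)w$ is a weighted sum of the forms
\[
 |\dof_E^j(v)|^{p/j-2}\,\dof_E^j(v)\cdot\dof_E^j(w),
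\]
each of the type used in \cite{HV}.
With these exponents, a product of derivatives of orders $j_1,\dots,j_n$ has the same homogeneity in $N_E$ as one derivative of order $j_1+\dots+j_n$.

We call $E$ an \emph{interior element} if $d_\Omega(x_E)\ge3\eps$, and a \emph{boundary element} otherwise.
For an interior element, put $Y_E\coloneqq\{x_{E'}:E'\in\Omega_h,\ |x_{E'}-x_E|\le\eps\}$.
For a boundary element, choose a point $y_E\in\partial\Omega$ closest to $x_E$.
The local residual of a smooth function $w$ is
\begin{equation}\label{eq:res}
 R_E(w)\coloneqq
 \begin{cases}
 \displaystyle\max_{x\in X_E,\ y\in Y_E}F_y[w](x)&\text{if $E$ is an interior element},\\[2mm]
 w(x_E)-g(y_E)&\text{if $E$ is a boundary element}.
 \end{cases}
\end{equation}
The set of discrete subsolutions is
\[
 \cK_h\coloneqq\{v\in V_h^k: R_E(v_E)+s_E(v)\le0\ \text{ for all }E\in\Omega_h\}.
\]
The discrete problem reads: Find $u_h=(u_E)_E\in\cK_h$ such that
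\begin{equation}\label{eq:scheme}
 J(u_h)=\max_{v\in\cK_h}J(v),\qquad\text{where}\quad J(v)\coloneqq\sum_{E\in\Omega_h}|E|\,v_E(x_E).
\end{equation}

\begin{remark}[Size of the problem]\label{rem:size}
Problem~\eqref{eq:scheme} has $O(h^{-d})$ unknowns, a linear objective and one convex constraint per element.
Each constraint involves only the unknowns of the neighbours, whose number is bounded independently of $h$ and of the equation.
The set $Y_E$ enlarges the set of controls and couples no further unknowns.
Since $\#Y_E\lesssim\theta^{-d}$, checking all constraints takes $O(h^{-d(1+m/(k+1))})$ evaluations of $F$.
\end{remark}

\begin{remark}[Structure of the residual]\label{rem:structure}
In both cases of \eqref{eq:res}, $R_E(w)$ is the supremum of a non-empty family of expressions $\cL w(x)-\sff$.
Here $x\in X_E\cup\{x_E\}$, $\sff\in\R$, and
\[
 \cL w=-\tr(aD^2w)-b\cdot\nabla w+cw
\]
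has constant coefficients and order at most $m$.
Moreover $a\ge0$, $c\ge0$ and $|a|+|b|+c+|\sff|\lesssim1$.
We call $(\cL,\sff,x)$ a \emph{test} of $E$.
\end{remark}

\section{Solvability and stability of the discrete scheme}\label{sec:stability}
\subsection{Properties of the degrees of freedom and of the stabilization}
\begin{lemma}[Local and global bounds]\label{lem:dof}
Let $v\in V_h^k$, $E\in\Omega_h$ and $0\le i\le k+1$. Then
\begin{subequations}\label{eq:local}
\begin{gather}
 h^i\|D^i(v_E-v_E(x_E))\|_{L^\infty(B_E)}\lesssim\sum_{j=\max\{i,1\}}^k|\dof_E^j(v)|,\label{eq:local.a}\\
 \max_{E'\in\cN_E}h^i\|D^i(v_{E'}-v_E)\|_{L^\infty(B_E)}\lesssim|\dof_E^{k+1}(v)|\lesssim\max_{E'\in\cN_E}\|v_{E'}-v_E\|_{L^\infty(B_E)}.\label{eq:local.b}
\end{gather}
\end{subequations}
Moreover, for any two elements $E_1,E_2$ and points $x_1\in E_1$, $x_2\in E_2$,
\begin{equation}\label{eq:chain}
 |v_{E_1}(x_1)-v_{E_2}(x_2)|\lesssim\Big(1+\frac{|x_1-x_2|}h\Big)\max_{E\in\Omega_h}\ \max_{1\le j\le k+1}|\dof_E^j(v)|.
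\end{equation}
\end{lemma}
\begin{proof}
The bounds \eqref{eq:local} follow by scaling from the equivalence of norms on $\Pol^k$.
Since $\Omega$ is a connected Lipschitz domain, $x_1$ and $x_2$ are joined in $\Ob$ by a curve of length $\lesssim|x_1-x_2|$.
By Assumption~\ref{ass:mesh}, this curve meets $\lesssim1+|x_1-x_2|/h$ elements.
They contain a chain from $E_1$ to $E_2$ in which consecutive elements touch.
Summing \eqref{eq:local} with $i=0$ along the chain gives \eqref{eq:chain}.
\end{proof}

\begin{lemma}[Coercivity and growth of $s_E$]\label{lem:stab}
For all $v,w\in V_h^k$ and $E\in\Omega_h$,
\begin{subequations}
\begin{align}
 |\dof_E^j(v)|&\le\eta\,(\theta N_E(v))^j\qquad(1\le j\le k+1),\label{eq:s.dof}\\
 s_E'(v)v&\ge3s_E(v),\label{eq:s.coer}\\
 |s_E'(v)w|&\le p\sum_{j=1}^{k+1}N_E(v)^{p-j}\,\theta^{-j}|\dof_E^j(w)|.\label{eq:s.growth}
\end{align}
\end{subequations}
\end{lemma}
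\begin{proof}
Put $\xi_j(v)\coloneqq\dof_E^j(v)/(\eta\theta^j)$.
By \eqref{eq:stab} we have $|\xi_j(v)|\le N_E(v)^j$, which is \eqref{eq:s.dof}.
The other two bounds follow from $3\le p/j\le p$ and
\[
 s_E'(v)w=\eta\sum_{j=1}^{k+1}\frac pj\,|\xi_j(v)|^{p/j-2}\,\xi_j(v)\cdot\xi_j(w).\qedhere
\]
\end{proof}

\subsection{Properties of the interpolation operator}
\begin{lemma}[Consistency]\label{lem:interp}
Let $w$ be smooth, with $|D^jw|\le M\eta\eps^{-j}$ on $B_E$ for $1\le j\le k+1$.
Then
\[
 N_E(I_hw)\le C(M)\qquad\text{and}\qquad R_E(T_Ew)\le R_E(w)+C(M)\,\eta .
\]
\end{lemma}
\begin{proof}
For $j\le k$ we have $|\dof_E^j(I_hw)|\lesssim h^j|D^jw(x_E)|\le M\eta\theta^j$.
For $j=k+1$ the same bound follows from \eqref{eq:local.b} and \eqref{eq:taylor}.
This proves the first claim.
For $i\le m$, \eqref{eq:taylor} gives $|D^i(w-T_Ew)|\lesssim M\eta\theta^{k+1}h^{-i}\le M\eta$ on $E$.
The second claim follows by Remark~\ref{rem:structure}.
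\end{proof}

Since $\eta\eps^{-j}\ge1$ for $j\ge1$, the lemma applies to $z$ with $M\lesssim1$.
By \eqref{eq:z} we have $R_E(z)\le-\nu+C\eta$.
Hence, for $h\le h_0$,
\begin{equation}\label{eq:zh}
 R_E(T_Ez)\le-\nu/2\quad\text{for all }E\in\Omega_h,\qquad\text{and}\qquad I_hz\in\cK_h .
\end{equation}

\subsection{Existence of a discrete solution}
The analysis uses one more length,
\[
 \ell\coloneqq\sqrt{h\eps}=h\,\theta^{-1/2}.
\]
Since $\theta\le\frac14$, we have $2h\le\ell\le\eps/2$.

\begin{theorem}[Existence and a priori bounds]\label{thm:exist}
Problem~\eqref{eq:scheme} has a solution.
Every solution satisfies, for all $E,E'\in\Omega_h$, $x\in E$ and $x'\in E'$,
\begin{subequations}\label{eq:apriori}
\begin{align}
 N_E(u_h)&\le\theta^{-1/2},\label{eq:ap.N}\\
 |u_E(x)-u_{E'}(x')|&\lesssim\eta\,(1+|x-x'|/\ell),\label{eq:ap.osc}\\
 |D^iu_E(x)|&\lesssim\eta h^{-m}\qquad(0\le i\le m).\label{eq:ap.crude}
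\end{align}
\end{subequations}
\end{theorem}
\begin{proof}
By \eqref{eq:zh}, the closed set $\{v\in\cK_h:J(v)\ge J(I_hz)\}$ is not empty.
We prove \eqref{eq:apriori} for every $v$ in this set.
The set is then compact, and existence follows.

\step{Bound on the stabilization.}
Let $N\coloneqq\max\{1,\max_EN_E(v)\}$.
By \eqref{eq:s.dof}, $|\dof_E^j(v)|\le\eta\theta^jN^{k+1}$.
Since $J(v)\ge J(I_hz)$, at least one element satisfies $v_E(x_E)\ge-C$.
Lemma~\ref{lem:dof} then gives, on every element,
\[
 v_E\ge-C-C\eta\eps^{-1}N^{k+1},\qquad |D^iv_E|\lesssim\eta\eps^{-i}N^{k+1}\quad(1\le i\le m).
\]
Take any test of $E$.
Using the constraint, $c\ge0$ and $\eta\eps^{-m}\ge1$, we get
\[
 \eta N_E(v)^p\le\sff-\cL v_E(x)\lesssim\eta\eps^{-m}N^{k+1}.
\]
As $p=3(k+1)$, this yields $N^{2(k+1)}\lesssim\eps^{-m}$, that is, $(\theta N^2)^{k+1}\lesssim h^m\eps^{-m}=\theta^m$.
The right-hand side tends to zero with $h$, which proves \eqref{eq:ap.N}.

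\step{Pointwise bounds.}
We now have $|\dof_E^j(v)|\le\eta\theta^{1/2}=\eta h/\ell$ for all $j$.
Thus \eqref{eq:chain} gives \eqref{eq:ap.osc}, and \eqref{eq:local.a} gives \eqref{eq:ap.crude} for $i\ge1$.
One element has $v_E(x_E)\ge-C$, and every boundary element has $v_E(x_E)\le C$.
By \eqref{eq:ap.osc}, $|v_E|\lesssim1+\eta/\ell\lesssim\eta h^{-m}$ on every element.
\end{proof}

We do not claim uniqueness.
From now on, $u_h$ is any solution of \eqref{eq:scheme}.

\subsection{Main stability result}
\subsubsection{Discrete chain rule}
For $\kappa\in(0,1]$, define
\[
 \Phi(t)\coloneqq\frac\eta\kappa\big(\exp(\kappa t/\eta)-1\big).
\]
This function is increasing and convex with $\Phi(0)=0$, so $\Phi(t)\le t\Phi'(t)$.
For every smooth function $w$ and every $\cL$ as in Remark~\ref{rem:structure}, we obtain Kato's inequality
\begin{equation}\label{eq:kato}
 \cL[\Phi(w)]=\Phi'(w)\cL w-\Phi''(w)\,a\nabla w\cdot\nabla w+c\big(\Phi(w)-w\Phi'(w)\big)\le\Phi'(w)\cL w .
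\end{equation}
The space $V_h^k$ is not closed under composition with $\Phi$.
The next lemma, proved in Appendix~\ref{app:chain}, measures the defect.

\begin{lemma}[Discrete chain rule]\label{lem:chain}
Let $e\in V_h^k$, and define $\psi\in V_h^k$ by $\psi_{E}\coloneqq T_{E}[\Phi(e_{E})]$ for all $E\in\Omega_h$.
Fix an element $E$, and suppose that for some $N$ with $0<\theta N\le1$,
\[
 |\dof_E^j(e)|\le\eta(\theta N)^j\qquad(1\le j\le k+1).
\]
Let $x\in E$ and $\lambda\coloneqq\Phi'(e_E(x))$.
Then, with hidden constants independent of $\kappa$ and $N$,
\begin{subequations}
\begin{align}
 |D^i(\psi_E-\Phi(e_E))(x)|&\lesssim\kappa\lambda\,\eta N^{k+1}&&(0\le i\le m),\label{eq:cr.a}\\
 |\dof_E^j(\psi-\lambda e)|&\lesssim\kappa\lambda\,\eta(\theta N)^j&&(1\le j\le k+1).\label{eq:cr.b}
\end{align}
\end{subequations}
\end{lemma}

\subsubsection{Approximate comparison principle}
\begin{theorem}[Approximate comparison principle]\label{thm:comp}
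There are constants $\kappa\in(0,1]$ and $C_*>0$ with the following property.
Let $K\ge1$ satisfy $\theta K\le\frac12$, and let $w_h=(w_E)_E\in V_h^k$ satisfy
\begin{equation}\label{eq:strict}
 N_E(w_h)\le K\qquad\text{and}\qquad R_E(w_E)\le-C_*K^p\eta\qquad\text{for all }E\in\Omega_h .
\end{equation}
Then
\begin{equation}\label{eq:exp}
 \sum_{E\in\Omega_h}|E|\exp\Big(\frac\kappa\eta\,(w_E-u_E)(x_E)\Big)\le|\Omega| .
\end{equation}
In particular, $w_E(x_E)\le u_E(x_E)+C\eta|\log h|$ for all $E\in\Omega_h$.
\end{theorem}
\begin{proof}
Set $e\coloneqq w_h-u_h$ and define $\psi$ as in Lemma~\ref{lem:chain}.
We show that $u_h+t\psi\in\cK_h$ for small $t>0$.

Fix an element $E$ and a test $(\cL,\sff,x)$ of $E$.
Put
\[
 G(v)\coloneqq\cL v_E(x)-\sff+s_E(v),\qquad\text{so that}\qquad G'(u_h)\psi=\cL\psi_E(x)+s_E'(u_h)\psi .
\]
The set $\cK_h$ is defined by all the inequalities $G\le0$.
Let $n\coloneqq N_E(u_h)$, $N\coloneqq n+K$ and $\lambda\coloneqq\Phi'(e_E(x))>0$.
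By \eqref{eq:ap.N} we have $\theta N\le1$.
By \eqref{eq:s.dof}, $|\dof_E^j(e)|\le\eta\theta^j(n^j+K^j)\le\eta(\theta N)^j$.
Hence Lemma~\ref{lem:chain} applies.

\step{First term.}
By \eqref{eq:cr.a}, \eqref{eq:kato} and $N\ge1$,
\[
 \cL\psi_E(x)\le\lambda\big[\cL e_E(x)+C\kappa\eta N^p\big].
\]
Moreover $\cL w_E(x)-\sff\le R_E(w_E)$ and $\cL u_E(x)-\sff=G(u_h)-\eta n^p$.
Therefore
\begin{equation}\label{eq:T1}
 \cL\psi_E(x)\le\lambda\big[R_E(w_E)-G(u_h)+\eta n^p+C\kappa\eta N^p\big].
\end{equation}

\step{Second term.}
Write $\psi=-\lambda u_h+\lambda w_h+(\psi-\lambda e)$.
We use \eqref{eq:s.coer} for the first part and \eqref{eq:s.growth} for the other two, together with \eqref{eq:s.dof} and \eqref{eq:cr.b}.
This gives
\begin{equation}\label{eq:T2}
 s_E'(u_h)\psi\le\lambda\eta\Big[-3n^p+p\sum_{j=1}^{k+1}n^{p-j}K^j+C\kappa N^p\Big].
\end{equation}

\step{Absorption.}
Young's inequality gives $p\sum_jn^{p-j}K^j\le n^p+CK^p$, and we have $N^p\le2^{p-1}(n^p+K^p)$.
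We fix $\kappa$ so small that the two terms $C\kappa N^p$ in \eqref{eq:T1} and \eqref{eq:T2} add up to at most $n^p+K^p$.
The terms in $n^p$ then cancel, and
\[
 G'(u_h)\psi\le\lambda\big[R_E(w_E)-G(u_h)+C_1K^p\eta\big]
\]
with a constant $C_1$ independent of $K$.
Taking $C_*\coloneqq C_1+2$ and using \eqref{eq:strict}, we find that
\begin{equation}\label{eq:descent}
 G(u_h)\ge-\eta\qquad\Longrightarrow\qquad G'(u_h)\psi\le-\lambda\eta .
\end{equation}

\step{Conclusion.}
Keep $h$ fixed.
We have $G(u_h+t\psi)=G(u_h)+tG'(u_h)\psi+o(t)$ uniformly over all elements and tests, because the remainder comes only from the finitely many functions $s_E$.
The numbers $G'(u_h)\psi$ are uniformly bounded, and $\lambda$ takes finitely many positive values.
For small $t>0$, the inequalities with $G(u_h)<-\eta$ therefore remain valid, and so do the others by \eqref{eq:descent}.
Thus $u_h+t\psi\in\cK_h$.
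The maximality of $u_h$ gives
\[
 0\ge J(\psi)=\sum_{E\in\Omega_h}|E|\,\Phi(e_E(x_E)),
\]
which is \eqref{eq:exp}.
The last assertion follows from $|E|\gtrsim h^d$.
\end{proof}

\section{A priori error estimates}\label{sec:error}
The two sides of the error need different arguments.
The lower bound on $u_h$ follows from Theorem~\ref{thm:comp}, applied to a regularization of $u$.
For the upper bound we regularize $u_h$ and use it as a test function for $u$.

\subsection{Preliminary results}
Set $\delta\coloneqq\eps^{2-\beta}/(2+2[u]_\beta)$.
Then $\eps^2/\delta\lesssim\eta$, and
\begin{equation}\label{eq:delta}
 \frac{|x-y|^2}{2\delta}\le|u(x)-u(y)|\qquad\Longrightarrow\qquad|x-y|<\eps .
\end{equation}
The following lemma is a form of the usual doubling of variables \cite{CIL}.
It allows the coefficients to be moved by a distance of order $\eps$ at a cost of order $\eta$.
Appendix~\ref{app:doubling} gives a direct proof.

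\begin{lemma}[Shift of the coefficients]\label{lem:doubling}
Let $d_\Omega(x)\ge\eps$, let $y\in\R^d$, and let $\bar y\in\Ob$ satisfy $|\bar y-x|\le3\eps$.
Let $\phi$ be a function defined near $x$ that has a second-order Taylor expansion at $x$.
In the statements below, $x'$ ranges over a neighbourhood of $x$ and $y'$ over $\R^d$.
\begin{enumerate}
\item[(i)] If $(x,y)$ maximizes $u(y')-\phi(x')-\frac{|x'-y'|^2}{2\delta}$, then $F(\bar y,u(x),\nabla\phi(x),D^2\phi(x))\le C\eta$.
\item[(ii)] If $(x,y)$ maximizes $\phi(x')-u(y')-\frac{|x'-y'|^2}{2\delta}$, then $F(\bar y,u(x),\nabla\phi(x),D^2\phi(x))\ge-C\eta$.
\end{enumerate}
The constant does not depend on $\phi$.
\end{lemma}

\subsection{Lower bound on the discrete solution}
\begin{lemma}[Regularization of $u$]\label{lem:w}
There is $w\in C^\infty(\R^d)$ such that
\[
 |w-u|\lesssim\eta,\qquad|D^jw|\lesssim\eta\eps^{-j}\quad(1\le j\le k+1),\qquad R_E(w)\le C\eta\quad(E\in\Omega_h).
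\]
\end{lemma}
\begin{proof}
Let $U(x)\coloneqq\max_{y\in\R^d}\{u(y)-|x-y|^2/(2\delta)\}$ and $w\coloneqq\varphi_\eps*U$.
By \eqref{eq:delta}, the maximum is attained within distance $\eps$ of $x$, so $0\le U-u\lesssim\eta$.
The oscillation of $U$ on balls of radius $\eps$ is thus $\lesssim\eta$, which gives the first two bounds.
On a boundary element we have $R_E(w)=w(x_E)-u(y_E)\le C\eta$.

Let $E$ be an interior element, $x\in X_E$ and $\bar y\in Y_E$.
The function $U+|\cdot|^2/(2\delta)$ is convex.
By Alexandrov's theorem, $U$ has a second-order expansion almost everywhere, and its distributional Hessian is the sum of the pointwise Hessian $D^2U$ and a positive semidefinite measure \cite[Sections~6.3--6.4]{EG}.
Every $x'\in B(x,\eps)$ satisfies $d_\Omega(x')\ge\eps$ and $|\bar y-x'|\le3\eps$.
Lemma~\ref{lem:doubling}(i) with $\phi=U$, together with $|U-u|\lesssim\eta$, gives for almost every such $x'$ and all $\alpha$
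\[
 -\tr(a^\alpha(\bar y)D^2U(x'))-b^\alpha(\bar y)\cdot\nabla U(x')+c^\alpha(\bar y)U(x')-f^\alpha(\bar y)\le C\eta .
\]
We integrate against $\varphi_\eps(x-x')$ and use $D^2w\ge\varphi_\eps*D^2U$ and $a^\alpha\ge0$.
This yields $F_{\bar y}[w](x)\le C\eta$.
\end{proof}

\begin{theorem}[Lower bound]\label{thm:lower}
We have $u-u_h\le C\eta|\log h|$ in $\Omega$, and $\|(u-u_h)_+\|_{L^r(\Omega)}\lesssim r\eta$ for $1\le r<\infty$.
\end{theorem}
\begin{proof}
Take $w$ from Lemma~\ref{lem:w} and set $w_h\coloneqq I_h((1-\tau)w+\tau z)$ with $\tau\in[0,1]$.
By Lemma~\ref{lem:interp}, $N_E(w_h)\le K$ for a constant $K\ge1$ independent of $\tau$ and $h$.
The convexity of $R_E$, Lemmas~\ref{lem:interp} and~\ref{lem:w}, and \eqref{eq:zh} give
\[
 R_E(w_E)\le C_2\eta-\tau\nu/2 .
\]
Choose $\tau\coloneqq2(C_2+C_*K^p)\eta/\nu$.
For $h\le h_0$ we have $\tau\le1$ and $\theta K\le\frac12$, so Theorem~\ref{thm:comp} applies.
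For $x\in E$ we have $|u(x)-w_E(x_E)|\lesssim\eta$, and $|u_E(x)-u_E(x_E)|\lesssim\eta$ by \eqref{eq:ap.osc}.
Hence
\[
 u(x)-u_E(x)\le(w_E-u_E)(x_E)+C\eta .
\]
The first claim follows from the last assertion of Theorem~\ref{thm:comp}.
The second follows from \eqref{eq:exp} and the inequality $t_+^r\le r^r\exp(t)$.
\end{proof}

\subsection{Upper bound on the discrete solution}
We glue the local polynomials and then mollify:
\[
 \chi_E\coloneqq\varphi_{\rho h}*\mathbf 1_E,\qquad V\coloneqq\sum_{E\in\Omega_h}\chi_Eu_E,\qquad W\coloneqq\varphi_\ell*V .
\]
Let $\Omega^\eps\coloneqq\{x:d_\Omega(x)\ge\eps\}$, which is compact and not empty for $h\le h_0$.

\begin{lemma}[Regularization of $u_h$]\label{lem:W}
Let $E_0\in\Omega_h$ and $x\in E_0\cap\Omega^\eps$.
Then $|W(x)-u_{E_0}(x)|\lesssim\eta$, and at least one of the following holds:
\begin{enumerate}
\item[(a)] $W(x)\le u(x)+C\eta$;
\item[(b)] $d_\Omega(x)\ge2\eps$ and $F_{\bar y}[W](x)\le C\eta$, where $\bar y\coloneqq x_{E_0}$.
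\end{enumerate}
\end{lemma}
\begin{proof}
Let $B\coloneqq B(x,\ell)$.
Only elements meeting $B$ are considered below, and their total measure is $\lesssim\ell^d$.
Near $B$ we have $\sum_E\chi_E=1$, because $d_\Omega\ge\eps/2>\rho h$ on $B$.
Near $E\cap B$, therefore,
\[
 V-u_E=\sum_{E'\in\cN_E}\chi_{E'}(u_{E'}-u_E).
\]
From $|D^i\chi_{E'}|\lesssim h^{-i}$, \eqref{eq:local.b} and \eqref{eq:s.dof} we obtain
\begin{equation}\label{eq:glue}
 |D^i(V-u_E)|\lesssim h^{-i}\eta\,(\theta N_E(u_h))^{k+1}\qquad\text{on }E\cap B,\quad0\le i\le m .
\end{equation}
Taking $i=0$ and using \eqref{eq:ap.N} and \eqref{eq:ap.osc}, we get $|W(x)-u_E(x')|\lesssim\eta$ whenever $E$ meets $B$ and $x'\in E$.
This proves the first claim.
If a boundary element $E$ meets $B$, it also gives (a), since $u_E(x_E)\le u(y_E)\le u(x)+C\eta$.

Suppose now that all elements meeting $B$ are interior.
Then $d_\Omega(x)\ge3\eps-h\ge2\eps$.
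Moreover $\bar y\in Y_E$ for each of these elements, because $|\bar y-x_E|\le\ell+2h\le\eps$.
Fix $\alpha\in\mathcal A$, let $\cL$ be the operator with coefficients $a^\alpha(\bar y),b^\alpha(\bar y),c^\alpha(\bar y)$, and put $\sff\coloneqq f^\alpha(\bar y)$.
The polynomial
\[
 q_E\coloneqq\cL u_E-\sff+s_E(u_h)\in\Pol^k
\]
is non-positive on $X_E$.
By \eqref{eq:ap.crude} and $0\le s_E(u_h)\le-R_E(u_E)$, it satisfies $\|q_E\|_{L^\infty(E)}\lesssim\eta h^{-m}$.

\step{Gluing error.}
By \eqref{eq:glue}, $\theta^{k+1}=h^m$ and Young's inequality, on $E\cap B$ we have
\[
 |\cL(V-u_E)|\le C\eta N_E(u_h)^{k+1}\le s_E(u_h)+C\eta .
\]
With $\omega\coloneqq\varphi_\ell(x-\cdot)$, it follows that
\begin{equation}\label{eq:LW}
 \cL W(x)-\sff=\int_B\omega\,(\cL V-\sff)\le\sum_E\int_E\omega\,q_E+C\eta .
\end{equation}

\step{Quadrature error.}
On $E$, the function $\omega$ differs from its Taylor polynomial of degree $2k+1$ at $x_E$ by at most $C\ell^{-d}(h/\ell)^{2k+2}=C\ell^{-d}h^m$.
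The rule $Q_E$ has positive weights and integrates the product of that polynomial with $q_E$ exactly.
Since $Q_E(\omega q_E)\le0$, we obtain
\[
 \int_E\omega\,q_E\le Q_E(\omega q_E)+C|E|\ell^{-d}h^m\|q_E\|_{L^\infty(E)}\le C|E|\ell^{-d}\eta .
\]

\step{Conclusion.}
Inserting this into \eqref{eq:LW} gives $\cL W(x)-\sff\le C\eta$.
The supremum over $\alpha$ yields (b).
\end{proof}

\begin{theorem}[Upper bound]\label{thm:upper}
We have $u_h-u\le C\eta$ in $\Omega$.
\end{theorem}
\begin{proof}
If $x\in E\setminus\Omega^\eps$, then $E$ is a boundary element, and \eqref{eq:ap.osc} gives $u_E(x)\le u(y_E)+C\eta\le u(x)+C\eta$.
By Lemma~\ref{lem:W}, it remains to bound $W-u$ on $\Omega^\eps$.

Let $\phi\coloneqq(1-\tau)W+\tau z$, with $\tau\in(0,\frac12]$ chosen below.
Let $(x,y)$ attain
\[
 M\coloneqq\max_{(x',y')\in\Omega^\eps\times\R^d}\Big\{\phi(x')-u(y')-\frac{|x'-y'|^2}{2\delta}\Big\}.
\]
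Comparison with $(x,x)$ and \eqref{eq:delta} give $|x-y|<\eps$.
Hence
\begin{equation}\label{eq:M}
 \max_{\Omega^\eps}(\phi-u)\le M\le\phi(x)-u(x)+C\eta .
\end{equation}
We apply Lemma~\ref{lem:W} at $x$.

\step{Case (a).}
Since $z\le u$, we have $\phi(x)-u(x)\le C\eta$.

\step{Case (b).}
The point $x$ is interior to $\Omega^\eps$, so Lemma~\ref{lem:doubling}(ii) applies.
Suppose that $\phi(x)\ge u(x)$.
The monotonicity of $F$ in $r$, its convexity and \eqref{eq:z} then give
\[
 -C_3\eta\le F(\bar y,u(x),\nabla\phi(x),D^2\phi(x))\le F_{\bar y}[\phi](x)\le C_3\eta-\tau\nu ,
\]
with $C_3$ independent of $\tau$.
We choose $\tau\coloneqq3C_3\eta/\nu$, which is at most $\frac12$ for $h\le h_0$, and obtain a contradiction.
Thus $\phi(x)<u(x)$.

\step{Conclusion.}
In both cases \eqref{eq:M} gives $\phi-u\le C\eta$ on $\Omega^\eps$.
Therefore $(1-\tau)(W-u)\le C\eta+\tau(u-z)\le C\eta$ there.
\end{proof}

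Theorems~\ref{thm:exist}, \ref{thm:lower} and~\ref{thm:upper}, with the value of $\eta$ in \eqref{eq:scales}, give our main result.

\begin{corollary}[Error estimate]\label{cor:main}
Let Assumptions~\ref{ass:data} and~\ref{ass:mesh} hold, and let $k\ge m$.
For $h\le h_0$, Problem~\eqref{eq:scheme} has a solution, and every solution satisfies
\begin{equation}\label{eq:main}
 \|u-u_h\|_{L^\infty(\Omega)}\lesssim h^{\beta\left(1-\frac m{k+1}\right)}|\log h| .
\end{equation}
Moreover, $\|u-u_h\|_{L^r(\Omega)}\lesssim r\,h^{\beta(1-m/(k+1))}$ for $1\le r<\infty$.
\end{corollary}

\subsection{Summary of convergence rates}
Table~\ref{tab} compares \eqref{eq:main} with the earlier estimates for Lipschitz coefficients and solutions.
For general second-order equations, the lowest degree $k=2$ already gives order $1/3$ up to the logarithm.
The order exceeds $1/2$ from $k=4$ on, and from $k=2$ on for first-order equations.

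\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
Equation & Method & Stencil & Error\\
\midrule
first order & monotone \cite{CL} & fixed & $h^{1/2}$\\
diagonally dominant diffusion & monotone \cite{BJ05,BJ07} & fixed & $h^{1/5}$\\
diffusion along lattice directions & monotone \cite{K05} & fixed & $h^{1/2}$\\
general diffusion & semi-Lagrangian \cite{DJ} & widening & $h^{1/5}$\\
\midrule
first order, convex & scheme \eqref{eq:scheme} & fixed & $h^{k/(k+1)}|\log h|$\\
general diffusion & scheme \eqref{eq:scheme} & fixed & $h^{(k-1)/(k+1)}|\log h|$\\
\bottomrule
\end{tabular}
\caption{Maximum-norm errors for $\beta=1$. For time-dependent results, only the spatial part of the error is listed.}
\label{tab}
\end{table}

As $k$ grows, the order in \eqref{eq:main} tends to $\beta$, and the exponent in the count of Remark~\ref{rem:size} tends to $d$.
No method using the same samples of the data can exceed the order $\beta$.
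To see this, take the equation $u=f$ with $g=0$ and
\[
 f_\pm\coloneqq\pm\dist\big(\cdot,\ \partial\Omega\cup\{x_E:E\in\Omega_h\}\big)^\beta .
\]
Both problems satisfy Assumption~\ref{ass:data} uniformly in $h$, and their data agree at all points $x_E$.
Their solutions differ by $2(\rho h/2)^\beta$ at distance $\rho h/2$ from any $x_E$.
The error is thus at least $(\rho h/2)^\beta$ for one of them.

The result has limits.
The convexity of $F$ is essential, so Isaacs equations are not covered.
The scheme is tuned to rough solutions, and we claim no higher order for smooth ones.
We do not analyze the cost of solving the convex program, and we report no numerical tests.

\section{Examples}\label{sec:examples}
\subsection{Example 1. Discounted control on the torus}
Let $\Omega=\R^d/\mathbb Z^d$, let all coefficients be bounded in $C^{0,1}$ uniformly in $\alpha$, and let $c^\alpha\ge c_0>0$.
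This is the periodic case of the setting of \cite{BJ02,BJ05}.
The equation has a unique viscosity solution, which is H\"older continuous.
It is Lipschitz if $c_0$ is large in terms of the Lipschitz constants of $\sigma^\alpha$ and $b^\alpha$ \cite{BJ02}.
A negative constant serves as $z$.

All elements are now interior, and neighbouring polynomials are compared in a local chart.
The existence of boundary elements was needed only at the end of the proof of Theorem~\ref{thm:exist}, to bound $v_E$ from above.
Here the constraint at a node $x\in X_E$ gives
\[
 c_0\,v_E(x)_+\lesssim1+\sum_{i=1}^m|D^iv_E(x)|\lesssim\eta h^{-m},
\]
so \eqref{eq:ap.crude} still holds.
The other proofs are unchanged, and Corollary~\ref{cor:main} applies.

\subsection{Example 2. Time-dependent problems}
Let $\Omega=O\times(0,T)$, where the last coordinate $x_d$ is time.
Assume that the last row of each $\sigma^\alpha$ vanishes and that the last component of each $b^\alpha$ equals $-1$.
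Then $z=-Cx_d$ is a strict subsolution for large $C$.
Let $u\in C^{0,\beta}(\Ob)$ be a solution, with data prescribed only on the parabolic boundary.
Whenever $y_E$ lies on the face $x_d=T$, we replace $g(y_E)$ in \eqref{eq:res} by a fixed constant $\bar g\ge\max u$.
Then \eqref{eq:main} holds on $O\times(0,T')$ with $T'\coloneqq T-5\eps$, with constants that also depend on $\bar g$.

Indeed, Section~\ref{sec:stability} and Theorem~\ref{thm:lower} only need the boundary values to be bounded and not smaller than $u(y_E)$.
At points with $x_d<T'$, the proof of Lemma~\ref{lem:W} involves no modified element.
In the proof of Theorem~\ref{thm:upper}, we restrict $x'$ to $\{x'_d<T'\}$ and add to $\phi$ the function $-\gamma/(T'-x_d)$, with $\gamma>0$.
This function is negative, tends to $-\infty$ as $x_d\to T'$, and does not increase $F_{\bar y}[\phi]$.
The argument therefore applies with constants independent of $\gamma$, and we let $\gamma\to0$.

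In particular, Lipschitz solutions of $\partial_tu+H(t,x,\nabla u)=0$, with $H$ of Bellman form and Lipschitz coefficients, are approximated on space-time meshes at the rate $h^{k/(k+1)}|\log h|$.

\subsection{Example 3. The Monge--Amp\`ere equation}
Let $\Omega$ be convex, and let $f\ge0$ with $f^{1/d}\in C^{0,\beta}(\Ob)$.
A convex viscosity solution of $\det D^2u=f$ is a viscosity solution of
\[
 \sup\big\{-\tr(AD^2u)+d\,(f\det A)^{1/d}:\ A=A^T\ge0,\ \tr A=1\big\}=0 ;
\]
see \cite{FJ}.
The coefficients $\sigma^A=A^{1/2}$ are constant, and $z=C|x|^2$ is a strict subsolution for large $C$.
If $u\in C^{0,\beta}(\Ob)$, Corollary~\ref{cor:main} gives the rate $h^{\beta(k-1)/(k+1)}|\log h|$ in any dimension.
The function $f$ may vanish, and no separate convexity constraint is imposed on $u_h$.

\appendix
\section{Proofs of technical lemmas}\label{app}
\subsection{Auxiliary estimate for the chain rule}\label{app:chain}
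\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Put $\mu\coloneqq\theta N\le1$, $e_0\coloneqq e_E(x_E)$ and $\lambda_0\coloneqq\Phi'(e_0)$.
For $E'\in\cN_E$, a set that includes $E$, let $P_{E'}\coloneqq(e_{E'}-e_0)/\eta$.
By \eqref{eq:local}, on $B_E$ and for $0\le i\le k+1$,
\begin{equation}\label{eq:P}
 h^i|D^iP_E|\lesssim\mu^i,\qquad h^i|D^i(P_{E'}-P_E)|\lesssim\mu^{k+1}.
\end{equation}
In particular, $|P_{E'}|\lesssim1$.
As $\lambda=\lambda_0\exp(\kappa P_E(x))$, we have $\lambda_0\lesssim\lambda$ and $|\lambda-\lambda_0|\lesssim\kappa\lambda$.
In view of the hypothesis on $e$, it suffices to prove both estimates with $\lambda_0$ in place of $\lambda$.

Let $\Theta(t)\coloneqq(\exp(\kappa t)-1-\kappa t)/\kappa$.
On bounded intervals, its derivatives of orders $1$ to $k+1$ are bounded by $C\kappa$.
We have $\Phi(e_{E'})=\Phi(e_0)+\lambda_0(e_{E'}-e_0)+\lambda_0\eta\,\Theta(P_{E'})$.
Since $T_{E'}$ preserves $\Pol^k$,
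\begin{equation}\label{eq:psi}
 \psi_{E'}-\lambda_0e_{E'}=\Phi(e_0)-\lambda_0e_0+\lambda_0\eta\,T_{E'}[\Theta(P_{E'})].
\end{equation}
By Fa\`a di Bruno's formula, $D^j[\Theta(P_E)]$ is a sum of terms $\Theta^{(n)}(P_E)\,D^{j_1}P_E\cdots D^{j_n}P_E$ with $n\ge1$ and $j_1+\dots+j_n=j$.
Thus \eqref{eq:P} gives
\begin{equation}\label{eq:fdb}
 h^j\|D^j[\Theta(P_E)]\|_{L^\infty(B_E)}\lesssim\kappa\mu^j\qquad(1\le j\le k+1).
\end{equation}

\step{Pointwise estimate.}
We have $\psi_E-\Phi(e_E)=\lambda_0\eta\,(T_E[\Theta(P_E)]-\Theta(P_E))$.
By \eqref{eq:taylor} and \eqref{eq:fdb}, its derivatives of order $i\le m$ are bounded by $C\kappa\lambda_0\eta\mu^{k+1}h^{-m}=C\kappa\lambda_0\eta N^{k+1}$.
This is \eqref{eq:cr.a}.

\step{Case $j\le k$.}
Estimate \eqref{eq:cr.b} follows from \eqref{eq:psi} with $E'=E$ and from \eqref{eq:fdb}.

\step{Case $j=k+1$.}
By \eqref{eq:psi}, the jump of $\psi-\lambda_0e$ between $E'$ and $E$ equals $\lambda_0\eta$ times
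\[
 T_{E'}[\Theta(P_{E'})-\Theta(P_E)]+(T_{E'}-T_E)[\Theta(P_E)].
\]
By \eqref{eq:taylor} and \eqref{eq:fdb}, the second term is bounded on $B_E$ by $C\kappa\mu^{k+1}$.
For the first, write
\[
 \Theta(P_{E'})-\Theta(P_E)=(P_{E'}-P_E)\int_0^1\Theta'\big(P_E+t(P_{E'}-P_E)\big)\,dt .
\]
By \eqref{eq:P}, the derivatives of order $i\le k$ of this function are bounded on $B_E$ by $C\kappa\mu^{k+1}h^{-i}$.
Its Taylor polynomial at $x_{E'}$ is therefore bounded on $B_E$ by $C\kappa\mu^{k+1}$.
The last inequality in \eqref{eq:local.b} now gives \eqref{eq:cr.b}.
\end{proof}

\subsection{Auxiliary estimate for the shifted coefficients}\label{app:doubling}
\begin{proof}[Proof of Lemma~\ref{lem:doubling}]
Write $q\coloneqq\nabla\phi(x)$ and $X\coloneqq D^2\phi(x)$.

\step{Case (i).}
Comparison with $(x,x)$ and \eqref{eq:delta} give $|x-y|<\eps$.
Thus $y\in\Omega$ and $|y-\bar y|\le4\eps$.
Maximality in $x'$ gives $q=(y-x)/\delta$ and $X\ge-I/\delta$.
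Comparison with $(x+\xi,y+\zeta)$ then yields
\begin{equation}\label{eq:expand}
 u(y+\zeta)\le u(y)+q\cdot\zeta+\tfrac12X\xi\cdot\xi+\frac{|\zeta-\xi|^2}{2\delta}+o(|\xi|^2).
\end{equation}
Since $X+2I/\delta$ is positive definite, the formula
\begin{equation}\label{eq:Y}
 Y\zeta\cdot\zeta\coloneqq\min_{\xi\in\R^d}\Big\{X\xi\cdot\xi+\frac2\delta|\zeta-\xi|^2\Big\}
\end{equation}
defines a symmetric matrix $Y$, and the minimizer $\xi$ is a linear function of $\zeta$.
With this $\xi$, \eqref{eq:expand} implies \eqref{eq:jet}.
Hence $F(y,u(y),q,Y)\le0$.

In \eqref{eq:Y}, take for $\zeta$ and $\xi$ corresponding columns of $\sigma^\alpha(y)$ and $\sigma^\alpha(\bar y)$, and sum over the columns:
\[
 \tr(a^\alpha(y)Y)\le\tr(a^\alpha(\bar y)X)+\frac2\delta|\sigma^\alpha(y)-\sigma^\alpha(\bar y)|^2\le\tr(a^\alpha(\bar y)X)+C\eta .
\]
For the remaining terms,
\[
 |b^\alpha(y)-b^\alpha(\bar y)|\,|q|+|c^\alpha(y)u(y)-c^\alpha(\bar y)u(x)|+|f^\alpha(y)-f^\alpha(\bar y)|\lesssim\frac{\eps^2}\delta+\eps^\beta\lesssim\eta .
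\]
These bounds are uniform in $\alpha$, so $F(\bar y,u(x),q,X)\le F(y,u(y),q,Y)+C\eta\le C\eta$.

\step{Case (ii).}
Apply the same construction to $-u$ and $-\phi$, and change the sign of the resulting matrix.
We obtain $|x-y|<\eps$, $|q|\le\eps/\delta$, and a matrix $Y$ that satisfies the reverse of \eqref{eq:jet} together with
\[
 Y\zeta\cdot\zeta\ge X\xi\cdot\xi-\frac2\delta|\zeta-\xi|^2\qquad\text{for all }\xi,\zeta\in\R^d .
\]
The same estimates give $F(\bar y,u(x),q,X)\ge F(y,u(y),q,Y)-C\eta\ge-C\eta$.
\end{proof}
\end{document}
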